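\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\def\G{{\rm G}}
\def\H{{\rm H}}
\def\K{{\rm K}}
\def\P{{\rm P}}
\def\T{{\rm T}}
\def\U{{\rm U}}
\def\V{{\rm V}}
\def\W{{\rm W}}
\def\O{{\rm O}}
\def\Sp{{\rm Sp}}
\def\tr{{\rm tr}}
\def\reg{{\rm reg}}
\def\g{\mathfrak{g}}
\def\m{\mathbf{m}}
\def\tG{\widetilde{\G}}
\def\tH{\widetilde{\H}}
\def\tK{\widetilde{\K}}
\def\RR{\mathscr{R}}

\title[Occurrence and intertwining distributions]{Occurrence in Howe's correspondence and intertwining distributions for real dual pairs via the doubling zeta integral}
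\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The doubling zeta integral is expected to detect whether a representation occurs in Howe's correspondence. The work of Gan, Qiu and Takeda leaves this open at the real places. We prove it for every irreducible admissible representation of a real symplectic, metaplectic or unitary group, and of $\O^{*}(2n)$. It follows that their criterion for the non-vanishing of global theta lifts holds over every number field. It also follows that, for these groups, the intertwining distribution of $\Pi \otimes \Pi'$ is always a regularized integral of the character of $\Pi$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(\G, \G')$ be an irreducible reductive dual pair in the isometry group $\Sp(\W)$ of a real symplectic space, and let $\omega$ be the Weil representation of the metaplectic cover. Write $\RR(\tG, \omega)$ for the set of irreducible admissible representations of $\tG$ which are quotients of the space of smooth vectors of $\omega$. By a theorem of R.~Howe \cite{How1}, the maximal $\Pi$-isotypic quotient of this space is $\Pi \otimes \Pi'_{1}$, where $\Pi'_{1}$ has finite length and has a unique irreducible quotient $\Pi' = \theta(\Pi)$. The projection onto $\Pi \otimes \Pi'$ has a Weyl symbol $f_{\Pi \otimes \Pi'}$. This tempered distribution on $\W$ is called the intertwining distribution, and it determines both representations.

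One would like to read the correspondence off the character $\Theta_{\Pi}$. Besides the Cauchy-Harish-Chandra integral \cite{Prz3}, T.~Przebinda introduced for this purpose the formula
\begin{equation}\label{EqFormal}
f_{\Pi \otimes \Pi'} = \int_{\G} \Theta_{\Pi}(g^{-1})\, \T(g)\, dg,
\end{equation}
where $\T(g)$ is the Weyl symbol of $\omega(g)$. He proved it under hypotheses of convergence, positivity and non-vanishing \cite[Theorem~3.1]{Prz2}. In \cite[Section~7]{Mer}, A.~Merino obtained \eqref{EqFormal} for discrete series of unitary groups. In the equal rank case, he deduced that $\Theta_{\Pi}$ and its transfer give proportional distributions, and he raised the hope that this happens much more generally. For an arbitrary $\Pi$ there are two obstacles: the integral may diverge, and it might vanish although $\Pi$ occurs.

The doubling method removes the first obstacle. Let $\G$ be the isometry group of a skew-hermitian space $\V$ of dimension $n$ over $\mathbb{D} = \mathbb{R}$, $\mathbb{C}$ or $\mathbb{H}$, and let $\G'$ be that of a hermitian space of signature $(r, s)$. We assume that $\G$ is the smaller member, in the sense that
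\begin{equation*}
N := r+s \;\geq\; N_{0} := n - 1 + \frac{2}{\dim_{\mathbb{R}} \mathbb{D}}.
\end{equation*}
The matrix coefficients of $\omega$ span a submodule $R(r, s)$ of a degenerate principal series $I$ of the doubled group. The leading term of the zeta integral is a non-zero equivariant map $Z^{*}: I \to \Pi \otimes \Pi^{\vee}$ (see Section \ref{SectionHowe}). The second obstacle is then the following statement, which for $\mathbb{D} = \mathbb{R}, \mathbb{C}$ is the problem left open in \cite[Section~11]{GQT}.

\begin{conj}\label{Conj}
The representation $\Pi$ belongs to $\RR(\tG, \omega)$ if and only if $Z^{*}$ is non-zero on $R(r, s)$.
\end{conj}

The ``if'' part is clear. W.~T.~Gan, Y.~Qiu and S.~Takeda proved the analogue of the converse at non-archimedean, complex and split places, and for orthogonal groups. They also treated $N = N_{0}+1$. In the remaining real cases they obtain non-vanishing only after a possible change of the signature $(r, s)$. For this reason, their criterion for the non-vanishing of global theta lifts \cite[Theorem~1.3]{GQT} excludes, in general, symplectic groups over $\mathbb{Q}$ and unitary groups over CM fields (see also \cite{Yam}). J.-S.~Li had proved the non-vanishing of the integral for unitary representations in the stable range \cite{Li1} and for sufficiently regular discrete series \cite{Li2}. A.~Ichino proved it for all discrete series of $\U(p, q)$ \cite[Proposition~1.2]{Ich}, by adapting an argument of Atobe based on the Gan-Gross-Prasad conjecture. To our knowledge, the general case has remained open.

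In this paper we prove Conjecture \ref{Conj} for every irreducible admissible $\Pi$, unitary or not, and every signature (Corollary \ref{CoroConjecture}). This has three consequences.
\begin{enumerate}
\item The criterion of Gan, Qiu and Takeda holds with no condition at the archimedean places: in their range, a first occurrence theta lift of a cuspidal representation is non-zero if and only if all the local lifts are non-zero and the relevant $L$-value is non-zero (Theorem \ref{TheoGlobal}).
\item For every $\Pi \in \RR(\tG, \omega)$ we have, up to a non-zero constant,
\begin{equation*}
f_{\Pi \otimes \Pi'} = \lim_{z \to 0} z^{e} \int_{\G} \Theta_{\Pi}(g^{-1})\, |\Omega(g)|^{z}\, \T(g)\, dg.
\end{equation*}
Here $\Omega$ is the matrix coefficient of the Gaussian, the integral is continued meromorphically in $z$, and $e$ is the order of the pole of the zeta integral. The limit is zero if $\Pi$ does not occur (Theorem \ref{TheoIntertwining}). For unitary groups of equal rank, $\Theta_{\Pi}$ and $\Theta_{\Pi'}$ therefore always give proportional distributions (Corollary \ref{CoroDiagram}).
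\item In each dimension $N \geq N_{0}$, and for a fixed discriminant if $\mathbb{D} = \mathbb{R}$, the signatures for which $\Pi$ occurs form an interval (Corollary \ref{CoroConjecture}).
\end{enumerate}

Over a $p$-adic field, $I$ has at most two layers and the conjecture follows from the conservation relation. Over $\mathbb{R}$ the number of layers is unbounded, and one has to control the intermediate composition factors. We show in Proposition \ref{PropQuotient} that every composition factor $L$ of $I$ is a quotient of
\begin{equation*}
\omega^{\square}_{a, b} \otimes F_{k},
\end{equation*}
where $\omega^{\square}_{a, b}$ is the Weil representation of the doubled group for an explicit signature $(a, b)$, and $F_{k}$ is an explicit finite dimensional representation. Suppose that $L$ maps to $\Pi \otimes \Pi^{\vee}$ and that $\Pi$ occurs for $(r, s)$. Then the Weil representation of $\tG$ for the signature $(a+s, b+r)$ has a finite dimensional quotient with small weights. Classical invariant theory rules this out whenever $L$ is not a composition factor of $R(r, s)$.

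The idea of pairing two occurrences of $\Pi$ comes from the proofs of the conservation relation \cite{KR3, SZ}, where it leads to the trivial representation. The new ingredient here is the twist by $F_{k}$. We do not address the conjecture of \cite{Prz3} on the Cauchy-Harish-Chandra integral, nor the positivity of $f_{\Pi \otimes \Pi'}$.

\section{Howe correspondence and doubling zeta integral}
\label{SectionHowe}

Put $\delta = \dim_{\mathbb{R}} \mathbb{D} \in \{1, 2, 4\}$ and assume $n \geq 1$. According to the value of $\delta$, the group $\G$ is $\Sp_{n}(\mathbb{R})$, $\U(p, q)$ with $p+q = n$, or $\O^{*}(2n)$. We let $\tG$ be, respectively, the metaplectic double cover, the double cover defined by $\det^{1/2}$, or $\G$ itself. This group is connected. We write $\g$ for its complexified Lie algebra, and $M_{\g} = M/\g M$ for the coinvariants of a $\g$-module $M$.

For each signature $(r, s)$, the Weil representation of the dual pair defines a representation $\omega_{r, s}$ of $\tG$, and
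\begin{equation}\label{EqTensor}
\omega_{r, s} \otimes \omega_{r', s'} = \omega_{r+r', s+s'}, \qquad \overline{\omega_{r, s}} = \omega_{s, r}.
\end{equation}
We only consider irreducible admissible representations $\Pi$ on which the kernel of $\tG \to \G$ acts as it does on $\omega_{r, s}$. They correspond to the genuine representations of the preimage of $\G$ in $\widetilde{\Sp}(\W)$. A representation and its Harish-Chandra module are denoted by the same letter. Continuous maps refer to smooth vectors, and all other maps refer to Harish-Chandra modules and Fock models.

\begin{rema}\label{RemaDual}
If $\Pi \in \RR(\tG, \omega_{r, s})$ has lift $\Pi'$, then $\Pi^{\vee} \in \RR(\tG, \omega_{s, r})$ and its lift is $\Pi'^{\vee}$ (see \cite{Prz1, Sun, LST}).
\end{rema}

\begin{nota}\label{NotaWeights}
A maximal compact subgroup $\K$ of $\G$ is $\U(n/2)$, $\U(p) \times \U(q)$ or $\U(n)$. We define the \emph{coordinates} of a weight of $\tK$ as follows.
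\begin{itemize}
\item If $\delta = 1$, they are half of the usual ones.
\item If $\delta = 2$, they are the usual ones on $\U(p)$ and their negatives on $\U(q)$.
\item If $\delta = 4$, they are the usual ones.
\end{itemize}
We orient them so that the Gaussian of $\omega_{r, s}$ has all its coordinates equal to $\frac{\delta}{4}(r-s)$.
\end{nota}

Let $\H$ be the isometry group of $\V \oplus (-\V)$. It is $\Sp_{2n}(\mathbb{R})$, $\U(n, n)$ or $\O^{*}(4n)$. We define $\tH$, $\K_{\H} \supseteq \K \times \K$ and the coordinates of weights in the same way as for $\G$, and we write $\omega^{\square}_{r, s}$ for the Weil representations of $\tH$. Under the natural map $\iota: \tG \times \tG \to \tH$,
\begin{equation}\label{EqDoubling}
\omega^{\square}_{r, s} \circ \iota = \omega_{r, s} \boxtimes \omega_{s, r}.
\end{equation}

Let $\P \subseteq \H$ be the stabilizer of the diagonal, and let $\det_{\mathbb{R}} p$ be the real determinant of $p \in \P$ on the diagonal. For $c \in \frac{\delta}{4}\mathbb{Z}$, consider the character of $\tK_{\H}$ with all coordinates equal to $c$. Let $\chi_{c}$ be the locally constant character of $\widetilde{\P}$ which agrees with it on $\widetilde{\P} \cap \tK_{\H}$. For $\nu \in \mathbb{C}$, we denote by $I(\nu, c)$ the representation of $\tH$ on the smooth functions such that
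\begin{equation*}
\Phi(ph) = \chi_{c}(p)\, |{\det}_{\mathbb{R}}\, p|^{2\nu/\delta}\, \Phi(h) \qquad (p \in \widetilde{\P},\ h \in \tH).
\end{equation*}
It depends only on $\nu$ and on $c + \mathbb{Z}$. The unitary axis passes through
\begin{equation*}
\nu_{0} = \frac{\delta N_{0}}{4} = \frac{1}{2} + \frac{\delta(n-1)}{4}.
\end{equation*}

The scalar product of $\omega_{r, s}$ defines the Siegel-Weil map
\begin{equation*}
\omega^{\square}_{r, s} \ni u \otimes \bar{v} \longmapsto \Phi_{u, v} \in I\Big(\tfrac{\delta}{4}(r+s), \tfrac{\delta}{4}(r-s)\Big), \qquad \Phi_{u, v}(\iota(g, 1)) = \langle \omega_{r, s}(g)u, v\rangle.
\end{equation*}
It is $\tH$-equivariant and invariant under the diagonal action of $\widetilde{\G'}$. Its image is denoted by $R(r, s)$.

Let $x$ be the normalized Gaussian and $\Omega(g) = \langle \omega_{r, s}(g)x, x\rangle$. The function $|\Omega|$ depends only on $N = r+s$. It is $\tK$-bi-invariant, bounded by $1$, and decays like a negative power of $\|g\|$. For $\nu = \delta N/4$ and $\Phi \in I(\nu, c)$, the doubling zeta integral is
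\begin{equation*}
Z(z, \Phi) = \int_{\G} \Phi(\iota(g, 1))\, |\Omega(g)|^{z}\, \Pi(g)^{-1}\, dg,
\end{equation*}
understood in the weak sense. Multiplication by $|\Omega|^{z}$ amounts to extending $\Phi$ to a standard section of $I(\nu + \nu z, c)$.

\begin{theo}[\cite{KR2, LR, Yam}]\label{TheoZeta}
The integral $Z(z, \Phi)$ converges absolutely for ${\rm Re}(z) \gg 0$, and the family $Z(z, \cdot)$ continues meromorphically to $\mathbb{C}$. Let $e \geq 0$ be the order of its pole at $z = 0$. Then
\begin{equation*}
Z^{*} = \lim_{z \to 0} z^{e} Z(z, \cdot): I(\nu, c) \longrightarrow \Pi \otimes \Pi^{\vee}
\end{equation*}
is a non-zero continuous $\tG \times \tG$-equivariant map.
\end{theo}

\section{Explicit description of the degenerate principal series}

\begin{nota}
Let $\Lambda_{c}$ be the set of $\m = (m_{1}, \ldots, m_{n})$ with $m_{1} \geq \ldots \geq m_{n}$ and $m_{i} \in c + \mathbb{Z}$. We put $m_{i} = +\infty$ for $i < 1$ and $m_{i} = -\infty$ for $i > n$. The standard basis of $\mathbb{Z}^{n}$ is denoted by $(\mathbf{e}_{i})$. For $\m \in \Lambda_{c}$, let $\tau_{\m}$ be the following representation of $\tK_{\H}$.
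\begin{itemize}
\item If $\delta = 1$, it has usual highest weight $2\m$.
\item If $\delta = 2$, it is $\tau \boxtimes \tau^{\vee}$, where $\tau$ has highest weight $\m$.
\item If $\delta = 4$, it has highest weight $(m_{1}, m_{1}, \ldots, m_{n}, m_{n})$.
\end{itemize}
All the coordinates of the weights of $\tau_{\m}$ lie in $[m_{n}, m_{1}]$.
\end{nota}

The group $\H$ is of tube type, and $\P \backslash \H$ is the Shilov boundary. We use two classical results, written in the above normalization.

\begin{theo}[\cite{Sah, OZ}; see also \cite{LZ1, LZ2}]\label{TheoTransitions}
We have $I(\nu, c) = \bigoplus_{\m \in \Lambda_{c}} \tau_{\m}$. The image of $\tau_{\m}$ under the Lie algebra of $\H$ is contained in the sum of $\tau_{\m}$ and the $\tau_{\m \pm \mathbf{e}_{i}}$. Moreover:
\begin{enumerate}
\item if $\m + \mathbf{e}_{i} \in \Lambda_{c}$, then $\tau_{\m + \mathbf{e}_{i}}$ is reached if and only if $m_{i} \neq \frac{\delta}{2}(i-1) - \nu$;
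\item if $\m - \mathbf{e}_{i} \in \Lambda_{c}$, then $\tau_{\m - \mathbf{e}_{i}}$ is reached if and only if $m_{i} \neq \nu - \frac{\delta}{2}(n-i)$.
\end{enumerate}
\end{theo}

\begin{theo}[\cite{KR1, Zhu, LZ1, LZ2}]\label{TheoR}
For every signature $(r, s)$, the module $R(r, s)$ is generated by $\Phi_{x, x}$. It is the sum of the $\tau_{\m}$ such that
\begin{equation*}
m_{r+1} \leq \tfrac{\delta}{4}(r-s) \leq m_{n-s}.
\end{equation*}
\end{theo}

\begin{rema}\label{RemaFactors}
The representations $I(\nu, c)$ and $I(2\nu_{0} - \nu, c)$ are isomorphic for generic $\nu$, through the standard intertwining operator. Hence they have the same character, and the same composition factors, for all $\nu$. Since the $\tK_{\H}$-types have multiplicity one, the factor containing a given $\tau_{\m}$ is the same in both.
\end{rema}

Let $k \geq 0$ be an integer such that $\frac{k}{2} \in \frac{\delta}{4}\mathbb{Z}$. Apply Theorem \ref{TheoTransitions} with $\nu = -k/2$, taking $i = 1$ in (1) and $i = n$ in (2). We find that
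\begin{equation*}
F_{k} = \bigoplus_{k/2\, \geq\, m_{1},\ m_{n}\, \geq\, -k/2} \tau_{\m} \;\subseteq\; I\big(-\tfrac{k}{2}, \tfrac{k}{2}\big)
\end{equation*}
is a finite dimensional submodule. The coordinates of its weights have absolute value at most $k/2$. A maximal torus of $\K \times \K$ is one of $\K_{\H}$, so the same bound holds for the restriction of $F_{k}$ to $\iota(\tG \times 1)$.

Pointwise multiplication of functions is an equivariant map $I(\nu, c) \otimes I(\nu', c') \to I(\nu+\nu', c+c')$. We denote by $R(a, b) \cdot F_{k}$ the image of $R(a, b) \otimes F_{k}$.

\begin{lemme}\label{LemmaProduct}
Let $a, b \geq 0$ and $c^{\circ} = \frac{\delta}{4}(a-b)$. The submodule $R(a, b) \cdot F_{k}$ of $I\big(\frac{\delta}{4}(a+b) - \frac{k}{2}, c^{\circ} + \frac{k}{2}\big)$ is a quotient of $\omega^{\square}_{a, b} \otimes F_{k}$. It is the sum of the $\tau_{\m}$ such that
\begin{equation}\label{EqBox}
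m_{a+1} \leq c^{\circ} + \tfrac{k}{2}, \qquad m_{n-b} \geq c^{\circ} - \tfrac{k}{2}.
\end{equation}
\end{lemme}

\begin{proof}
The first assertion is clear. The highest weight of a constituent of $\tau_{\m^{\circ}} \otimes F_{k}$ is the sum of the highest weight of $\tau_{\m^{\circ}}$ and a weight of $F_{k}$. So Theorem \ref{TheoR} shows that every $\tK_{\H}$-type of the product satisfies \eqref{EqBox}.

Conversely, let $\m \in \Lambda_{c^{\circ} + k/2}$ satisfy \eqref{EqBox}. Let $f_{i}$ be the point of $[-\frac{k}{2}, \frac{k}{2}]$ closest to $m_{i} - c^{\circ}$, and put $m^{\circ}_{i} = m_{i} - f_{i}$. Both $f_{i}$ and $m^{\circ}_{i}$ are non-decreasing functions of $m_{i}$. Hence $\mathbf{f} \in \Lambda_{k/2}$ and $\m^{\circ} \in \Lambda_{c^{\circ}}$. By \eqref{EqBox}, $m^{\circ}_{a+1} \leq c^{\circ} \leq m^{\circ}_{n-b}$. Thus $\tau_{\m^{\circ}} \subseteq R(a, b)$ and $\tau_{\mathbf{f}} \subseteq F_{k}$.

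Their highest weight vectors are non-zero analytic functions on the connected group $\tH$. The product of these functions is therefore non-zero, and it is a highest weight vector of $\tau_{\m}$.
\end{proof}

\section{Composition factors as quotients of twisted Weil representations}
\label{SectionFactors}

From now on, we fix an integer $N \geq N_{0}$ and a number $c$ of the form $\frac{\delta}{4}(r-s)$ with $r+s = N$. We say that a signature $(r, s)$ is \emph{compatible} if $r+s = N$ and $\frac{\delta}{4}(r-s) \in c + \mathbb{Z}$. For $\delta = 2, 4$ the second condition is automatic, and for $\delta = 1$ it fixes the parity of $r$. Put
\begin{equation*}
\nu = \frac{\delta N}{4}, \qquad \nu^{*} = 2\nu_{0} - \nu \leq \nu_{0}, \qquad I = I(\nu, c), \qquad A(j) = \frac{\delta}{2}j - \nu^{*} \quad (j \in \mathbb{Z}).
\end{equation*}
The function $A$ is increasing. Since $\nu^{*} = 1 + \frac{\delta}{2}(n-1) - \nu$, we get, whenever $r+s \geq N$,
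\begin{equation}\label{EqA}
A(n-1-s) \leq \tfrac{\delta}{4}(r-s) - 1, \qquad -A(n-1-r) \geq \tfrac{\delta}{4}(r-s) + 1,
\end{equation}
with equalities if $r+s = N$. As $A(j+2) - A(j) = \delta$, it follows that each of the conditions $A(j) \in c + \mathbb{Z}$ and $-A(j) \in c + \mathbb{Z}$ holds for arbitrarily large $j$.

\begin{defn}\label{DefSignature}
Let $\m \in \Lambda_{c}$.
\begin{itemize}
\item Let $a$ be the least $j \geq 0$ such that $A(j) \in c + \mathbb{Z}$ and $m_{j+1} \leq A(j)$.
\item Let $b$ be the least $j \geq 0$ such that $-A(j) \in c + \mathbb{Z}$ and $m_{n-j} \geq -A(j)$.
\end{itemize}
We call $(a, b)$ the \emph{signature of} $\m$, and we put
\begin{equation*}
k = A(a) + A(b) = \tfrac{\delta}{2}(a+b) - 2\nu^{*}, \qquad c^{\circ} = \tfrac{\delta}{4}(a-b).
\end{equation*}
\end{defn}

With these notations,
\begin{equation}\label{EqAk}
c^{\circ} + \tfrac{k}{2} = A(a), \qquad c^{\circ} - \tfrac{k}{2} = -A(b), \qquad \tfrac{\delta}{4}(a+b) - \tfrac{k}{2} = \nu^{*}.
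\end{equation}

\begin{lemme}\label{LemmaSignature}
\begin{enumerate}
\item The number $k$ is a non-negative integer, and $\frac{k}{2} \in \frac{\delta}{4}\mathbb{Z}$.
\item For a compatible signature $(r, s)$, we have $\tau_{\m} \subseteq R(r, s)$ if and only if $r \geq n-b$ and $s \geq n-a$.
\end{enumerate}
\end{lemme}

\begin{proof}
(1) Both $A(a)$ and $-A(b)$ lie in $c + \mathbb{Z}$. So $k \in \mathbb{Z}$ and $\frac{k}{2} = A(a) - c^{\circ} \in \frac{\delta}{4}\mathbb{Z}$. If $a+b < n$, then $1 \leq a+1 \leq n-b \leq n$, and
\begin{equation*}
-A(b) \leq m_{n-b} \leq m_{a+1} \leq A(a).
\end{equation*}
If $a+b \geq n$, then $k \geq \frac{\delta}{2}n - 2\nu_{0} = \frac{\delta}{2} - 1 > -1$. In both cases $k \geq 0$.

(2) By the equality case of \eqref{EqA}, we have $m_{r+1} > \frac{\delta}{4}(r-s)$ if and only if $r < n$ and $m_{r+1} \geq -A(n-1-r)$. When this holds, the minimality of $b$ gives $b \leq n-1-r$. Conversely, if $b \leq n-1-r$, then
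\begin{equation*}
m_{r+1} \geq m_{n-b} \geq -A(b) \geq -A(n-1-r).
\end{equation*}
In the same way, $m_{n-s} < \frac{\delta}{4}(r-s)$ if and only if $a \leq n-1-s$. We conclude with Theorem \ref{TheoR}.
\end{proof}

\begin{prop}\label{PropQuotient}
The composition factor $L$ of $I$ which contains $\tau_{\m}$ is a quotient of $\omega^{\square}_{a, b} \otimes F_{k}$.
\end{prop}

\begin{proof}
By Remark \ref{RemaFactors}, we may regard $L$ as a composition factor of $I(\nu^{*}, c)$. By Lemma \ref{LemmaProduct} and \eqref{EqAk}, the module $M = R(a, b) \cdot F_{k}$ is the submodule of $I(\nu^{*}, c)$ formed by the $\tau_{\m'}$ such that
\begin{equation}\label{EqM}
m'_{a+1} \leq A(a), \qquad m'_{n-b} \geq -A(b).
\end{equation}
It contains $\tau_{\m}$. We claim that it is generated by $\tau_{\m}$.

Let $\m'$ satisfy \eqref{EqM}. We join $\m$ to $\m'$ by unit steps. First, for $i = 1, \ldots, n$ in this order, we raise the $i$-th entry to $m'_{i}$ if $m_{i} < m'_{i}$. Then, for $i = n, \ldots, 1$ in this order, we lower the $i$-th entry to $m'_{i}$ if $m_{i} > m'_{i}$. This path stays in $\Lambda_{c}$. We check that each step is allowed in $I(\nu^{*}, c)$ by Theorem \ref{TheoTransitions}.

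Consider a step which raises the $i$-th entry from $y$ to $y+1$, so that $m_{i} \leq y < m'_{i}$. It is forbidden only if $y = A(i-1)$. In that case $A(i-1) \in c + \mathbb{Z}$ and $m_{i} \leq A(i-1)$, hence $a \leq i-1$ by minimality. Then
\begin{equation*}
m'_{i} \leq m'_{a+1} \leq A(a) \leq A(i-1) = y,
\end{equation*}
which is a contradiction.

Consider a step which lowers the $i$-th entry from $y$ to $y-1$, so that $m'_{i} < y \leq m_{i}$. It is forbidden only if $y = -A(n-i)$. In that case $b \leq n-i$ by minimality, and
\begin{equation*}
m'_{i} \geq m'_{n-b} \geq -A(b) \geq -A(n-i) = y,
\end{equation*}
which is again a contradiction. The claim follows.

No proper submodule of $M$ contains $\tau_{\m}$, so every irreducible quotient of $M$ contains it. Hence $L$ is a quotient of $M$, and $M$ is a quotient of $\omega^{\square}_{a, b} \otimes F_{k}$.
\end{proof}

\section{Proof of Conjecture \ref{Conj}}

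We keep the notations of Section \ref{SectionFactors}. In the next statement, $\g$ acts on $L$ through the first factor of $\tG \times \tG$.

\begin{prop}\label{PropOrthogonality}
Let $L$ be the composition factor of $I$ containing $\tau_{\m}$, and let $(a, b)$ be the signature of $\m$. Let $(r, s)$ be any signature with $r+s \geq N$. If $r < n-b$ or $s < n-a$, then
\begin{equation*}
(L \otimes \omega_{s, r})_{\g} = 0.
\end{equation*}
\end{prop}

\begin{proof}
By Proposition \ref{PropQuotient}, \eqref{EqDoubling} and \eqref{EqTensor}, this space is a quotient of
\begin{equation*}
(\omega_{a+s, b+r} \otimes F_{k})_{\g} \otimes \omega_{b, a}.
\end{equation*}
Put $\gamma = \frac{\delta}{4}\big((a+s) - (b+r)\big) = c^{\circ} - \frac{\delta}{4}(r-s)$.

If $r < n-b$, then \eqref{EqAk} and \eqref{EqA} give
\begin{equation*}
c^{\circ} - \tfrac{k}{2} = -A(b) \geq -A(n-1-r) \geq \tfrac{\delta}{4}(r-s) + 1.
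\end{equation*}
So $\gamma \geq \frac{k}{2} + 1$ and $b+r < n$. If $s < n-a$, they give
\begin{equation*}
c^{\circ} + \tfrac{k}{2} = A(a) \leq A(n-1-s) \leq \tfrac{\delta}{4}(r-s) - 1.
\end{equation*}
So $\gamma \leq -\frac{k}{2} - 1$ and $a+s < n$.

In both cases, $\min(a+s, b+r) < n$ and the coordinates of the weights of $F_{k}$ have absolute value at most $|\gamma| - 1$. By Lemma \ref{LemmaAppendix}, $(\omega_{a+s, b+r} \otimes F_{k})_{\g} = 0$.
\end{proof}

\begin{theo}\label{TheoMain}
Let $\Pi$ be irreducible and admissible, and let $\ell: I \to \Pi \otimes \Pi^{\vee}$ be a non-zero $\g \times \g$-equivariant map. There exist integers $a, b \geq 0$ with the following properties.
\begin{enumerate}
\item If $r+s \geq N$ and $\Pi \in \RR(\tG, \omega_{r, s})$, then $r \geq n-b$ and $s \geq n-a$.
\item If $(r, s)$ is compatible, $r \geq n-b$ and $s \geq n-a$, then $\ell$ is non-zero on $R(r, s)$.
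\end{enumerate}
In particular, if $(r, s)$ is compatible and $\Pi \in \RR(\tG, \omega_{r, s})$, then $\ell$ is non-zero on $R(r, s)$.
\end{theo}

\begin{proof}
The module $I$ has finite length. Let $M$ be minimal among its submodules on which $\ell$ is non-zero. The sum $M'$ of the proper submodules of $M$ is killed by $\ell$. So $L = M/M'$ is irreducible, and $\ell$ induces a non-zero map $L \to \Pi \otimes \Pi^{\vee}$. Choose a $\tK_{\H}$-type $\tau_{\m}$ of $L$, and let $(a, b)$ be the signature of $\m$.

(1) Composing with a suitable linear form on $\Pi^{\vee}$, we get a non-zero $\g$-equivariant map $L \to \Pi$. It is surjective because $\Pi$ is irreducible and $\tG$ is connected. By Remark \ref{RemaDual}, there is also a surjection $\omega_{s, r} \to \Pi^{\vee}$. Hence $(L \otimes \omega_{s, r})_{\g}$ maps onto $(\Pi \otimes \Pi^{\vee})_{\g}$, which is non-zero. Proposition \ref{PropOrthogonality} gives the two inequalities.

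(2) By Lemma \ref{LemmaSignature}, $R(r, s)$ contains $\tau_{\m}$. This $\tK_{\H}$-type is contained in $M$ but not in $M'$, so it generates $M$. Therefore $M \subseteq R(r, s)$, and $\ell$ is non-zero on $R(r, s)$.
\end{proof}

\begin{coro}\label{CoroConjecture}
Conjecture \ref{Conj} holds. More precisely, there exist integers $a, b \geq 0$, depending on $\Pi$, $N$ and $c + \mathbb{Z}$, such that the following conditions on a compatible signature $(r, s)$ are equivalent:
\begin{enumerate}
\item $\Pi \in \RR(\tG, \omega_{r, s})$;
\item $r \geq n-b$ and $s \geq n-a$;
\item $Z^{*}$ is non-zero on $R(r, s)$.
\end{enumerate}
\end{coro}

\begin{proof}
Theorem \ref{TheoMain} with $\ell = Z^{*}$ shows that (1) implies (2) and that (2) implies (3). Assume (3). For suitable vectors $v$ and $\xi \in \Pi$, the map $u \mapsto Z^{*}(\Phi_{u, v})\xi$ is a non-zero continuous intertwining map from $\omega_{r, s}$ to $\Pi$. This gives (1).
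\end{proof}

\section{The intertwining distribution and a commutative diagram}

Fix a compatible signature $(r, s)$ and write $\omega = \omega_{r, s}$. For smooth vectors $u$ and $v$, let $\phi_{u, v}$ be their Wigner transform. This is the Schwartz function on $\W$ such that $f(\phi_{u, v}) = \langle Qu, v\rangle$ whenever $f$ is the Weyl symbol of an operator $Q$. In particular,
\begin{equation*}
\T(g)(\phi_{u, v}) = \Phi_{u, v}(\iota(g, 1)).
\end{equation*}
When $u$ and $v$ run through the Fock space, the $\phi_{u, v}$ span the space $\mathscr{F}(\W)$ of Hermite functions, which is dense in the Schwartz space.

Let $\Pi \in \RR(\tG, \omega)$. Denote by $\mathrm{pr}: \omega \to \Pi \otimes \Pi'$ and $\mathrm{pr}^{\vee}: \overline{\omega} \to \Pi^{\vee} \otimes \Pi'^{\vee}$ the quotient maps (see Remark \ref{RemaDual}). The intertwining distribution is defined, up to a non-zero constant, by
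\begin{equation*}
f_{\Pi \otimes \Pi'}(\phi_{u, v}) = \langle \mathrm{pr}(u), \mathrm{pr}^{\vee}(\bar{v})\rangle.
\end{equation*}

We need one more result: by a theorem of Z.~Geng and K.~Wu \cite{GW}, $\Pi'$ occurs exactly once in a composition series of $\Pi'_{1}$. This is not used in the other sections.

\begin{lemme}\label{LemmaUnique}
Let $\Pi \in \RR(\tG, \omega)$. Every continuous $\tG \times \tG$-equivariant map $\omega \otimes \overline{\omega} \to \Pi \otimes \Pi^{\vee}$ which is invariant under the diagonal action of $\widetilde{\G'}$ is a multiple of $\mathrm{pr} \otimes \mathrm{pr}^{\vee}$ followed by the pairing of $\Pi'$ with $\Pi'^{\vee}$.
\end{lemme}

\begin{proof}
Let $\Pi^{\vee} \otimes \Pi''_{1}$ be the maximal $\Pi^{\vee}$-isotypic quotient of $\overline{\omega}$. Such a map is given by an invariant pairing between $\Pi'_{1}$ and $\Pi''_{1}$, that is, by a morphism $\Pi'_{1} \to (\Pi''_{1})^{\vee}$. Suppose that it is non-zero. The unique irreducible quotient of its image is $\Pi'$. By Remark \ref{RemaDual}, the unique irreducible submodule of its image is also $\Pi'$. Since $\Pi'$ occurs only once in $\Pi'_{1}$, the image is equal to $\Pi'$. We conclude with Schur's lemma.
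\end{proof}

\begin{theo}\label{TheoIntertwining}
Let $\Pi$ be any irreducible admissible representation, and let $e$ be as in Theorem \ref{TheoZeta}. For $\phi \in \mathscr{F}(\W)$, the integral below converges absolutely for ${\rm Re}(z) \gg 0$, it continues meromorphically, and the limit
\begin{equation*}
\T^{\reg}(\Theta_{\Pi})(\phi) = \lim_{z \to 0} z^{e} \int_{\G} \Theta_{\Pi}(g^{-1})\, |\Omega(g)|^{z}\, \T(g)(\phi)\, dg
\end{equation*}
exists. Moreover:
\begin{enumerate}
\item if $\Pi \notin \RR(\tG, \omega)$, then $\T^{\reg}(\Theta_{\Pi}) = 0$;
\item if $\Pi \in \RR(\tG, \omega)$, then $\T^{\reg}(\Theta_{\Pi})$ is a non-zero multiple of $f_{\Pi \otimes \Pi'}$. In this case, $Z^{*}$ is the only continuous equivariant map $I \to \Pi \otimes \Pi^{\vee}$, up to a scalar.
\end{enumerate}
\end{theo}

\begin{proof}
Take $\phi = \phi_{u, v}$ with $u$ and $v$ in the Fock space. The function $\varphi_{z}(g) = \langle\omega(g)u, v\rangle |\Omega(g)|^{z}$ is $\tK$-finite on both sides. For ${\rm Re}(z) \gg 0$ it decays faster than any prescribed power of $\|g\|$. The character is locally integrable, and $|\Theta_{\Pi}(g)|\,\|g\|^{-d}$ is integrable for large $d$ by Harish-Chandra's estimates. So the integral converges absolutely for such $z$.

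For a smooth, compactly supported, $\tK$-bi-invariant function $\eta$, the definition of the character gives
\begin{equation*}
\int_{\G} \Theta_{\Pi}(g^{-1})\, \eta(g)\varphi_{z}(g)\, dg = \tr \int_{\G} \eta(g)\varphi_{z}(g)\, \Pi(g)^{-1}\, dg.
\end{equation*}
The trace is a finite sum of matrix coefficients, indexed by a set which does not depend on $\eta$ or $z$. Let $\eta$ increase to $1$. By dominated convergence, the integral of the statement is equal to $\tr\, Z(z, \Phi_{u, v})$. Hence it continues meromorphically, and
\begin{equation*}
\T^{\reg}(\Theta_{\Pi})(\phi_{u, v}) = \tr\, Z^{*}(\Phi_{u, v}).
\end{equation*}

By Corollary \ref{CoroConjecture}, the map $u \otimes \bar{v} \mapsto Z^{*}(\Phi_{u, v})$ is zero if $\Pi$ does not occur, which proves (1). If $\Pi$ occurs, it is a non-zero multiple of the map of Lemma \ref{LemmaUnique}. Taking the trace gives a non-zero multiple of $f_{\Pi \otimes \Pi'}(\phi_{u, v})$.

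Finally, let $\ell: I \to \Pi \otimes \Pi^{\vee}$ be another continuous equivariant map. By Lemma \ref{LemmaUnique}, $\ell - tZ^{*}$ vanishes on $R(r, s)$ for some scalar $t$. By Theorem \ref{TheoMain}, $\ell = tZ^{*}$.
\end{proof}

\begin{coro}\label{CoroDiagram}
Let $(\G, \G') = (\U(p, q), \U(r, s))$ with $p+q = r+s$. For every $\Pi \in \RR(\tG, \omega)$, there is a constant ${\rm C} \neq 0$ such that
\begin{equation*}
\T^{\reg}(\Theta_{\Pi}) = {\rm C}\, \T^{\reg}(\Theta_{\theta(\Pi)}).
\end{equation*}
\end{coro}

\begin{proof}
Here $N = N_{0}$, and the two groups play symmetric roles. By Theorem \ref{TheoIntertwining}, both sides are non-zero multiples of $f_{\Pi \otimes \Pi'}$.
\end{proof}

Thus the triangle considered in \cite{Mer} commutes up to a constant on all irreducible characters which occur, once $\T$ is regularized and the horizontal arrow is taken to be $\Theta_{\Pi} \mapsto \Theta_{\theta(\Pi)}$.

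\begin{rema}
Suppose that $\Pi \in \RR(\tG, \omega)$ and that Li's integrals
\begin{equation*}
\int_{\G} \langle\omega(g)u, v\rangle\, \langle\Pi(g)^{-1}\xi, \xi^{\vee}\rangle\, dg
\end{equation*}
converge absolutely for all $\tK$-finite vectors. Since $|\Omega| \leq 1$, the function $Z(z, \Phi_{u, v})$ stays bounded as $z$ decreases to $0$. Corollary \ref{CoroConjecture} then forces $e = 0$. So these integrals are not all zero, and by Lemma \ref{LemmaUnique} they realize $\Pi'$. This contains \cite[Proposition~1.2]{Ich}. For $p$-adic groups, see \cite{Cha}.
\end{rema}

\section{Non-vanishing of global theta lifts}

In this section, $F$ is a number field and $E$ is either $F$ or a quadratic extension of $F$. Let $\V$ and $\V'$ be spaces over $E$ of dimensions $n$ and $N$, one hermitian and the other skew-hermitian. Put $N_{0} = n+1$ if $\V$ is symplectic, $N_{0} = n$ if $E \neq F$, and $N_{0} = n-1$ if $\V$ is quadratic. We fix an additive character and splitting characters as in \cite{GQT}, and we write $\chi$ for the character attached to $\V'$.

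Let $\pi = \otimes_{v} \pi_{v}$ be an irreducible cuspidal automorphic representation of the isometry group of $\V$. If $\V$ is symplectic and $N$ is odd, we take instead a genuine representation of the metaplectic cover. We denote by $L(\cdot, \pi \times \chi)$ its complete standard $L$-function, defined by the doubling method.

\begin{theo}\label{TheoGlobal}
Assume that $N_{0} < N \leq 2N_{0}$ and that the Witt index of $\V'$ is at most $n$. Assume also that the theta lifts of $\pi$ to the smaller spaces of the Witt tower of $\V'$ vanish. Then the global theta lift of $\pi$ to the isometry group of $\V'$ is non-zero if and only if the two following conditions hold:
\begin{enumerate}
\item for every place $v$, the local theta lift of $\pi_{v}$ is non-zero;
\item $L(\cdot, \pi \times \chi)$ is holomorphic and non-zero at $\frac{N - N_{0} + 1}{2}$.
\end{enumerate}
\end{theo}

\begin{proof}
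The necessity is \cite[Theorem~1.3(i)]{GQT}. Assume (1) and (2). We use the Rallis inner product formula \cite[Theorem~1.2]{GQT}. For factorizable data, it expresses the inner product of two theta lifts of vectors of $\pi$ as
\begin{equation*}
[E:F] \cdot L\Big(\tfrac{N - N_{0} + 1}{2}, \pi \times \chi\Big) \cdot \prod_{v} Z^{*}_{v}.
\end{equation*}
Here $Z^{*}_{v}$ is the local zeta integral divided by the local $L$-factor, evaluated on a Siegel-Weil section. Almost all the factors are equal to $1$. So it is enough to show that each $Z^{*}_{v}$ is non-zero on the space of Siegel-Weil sections attached to $\V'_{v}$.

It is proved in \cite[Section~11]{GQT} that (1) implies this if $v$ is finite or complex, if $v$ splits in $E$, or if $\V$ is quadratic. At a remaining place, $v$ is real and the local dual pair is one of those of Section \ref{SectionHowe} with $\delta = 1$ or $2$. In the unitary case, we may multiply the forms by $\sqrt{-1}$ to make $\V_{v}$ skew-hermitian, and the splitting characters only twist the representations by powers of the determinant.

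By \cite{Yam} and \cite[Section~11]{GQT}, $Z^{*}_{v}$ is a non-zero equivariant map on the whole degenerate principal series. After the twist, it is therefore a map $\ell$ as in Theorem \ref{TheoMain}. By (1) and that theorem, it is non-zero on $R(r, s)$, where $(r, s)$ is the signature of $\V'_{v}$.
\end{proof}

\begin{rema}
In \cite[Theorem~1.3(ii)]{GQT}, the sufficiency is proved when $\V$ is quadratic, when $\V$ is symplectic and $F$ is totally complex, when $E \neq F$ splits at all archimedean places, or when $N = N_{0} + 1$. The range $N \leq N_{0}$ is treated in \cite{Yam}.
\end{rema}

\appendix

\section{A general lemma on finite dimensional quotients}

We use the coordinates of Notation \ref{NotaWeights}. For the trivial representation, the next lemma is a standard step in the proof of the conservation relation (see \cite{SZ}).

\begin{lemme}\label{LemmaAppendix}
Let $(R, S)$ be a signature with $\min(R, S) < n$, and put $\gamma = \frac{\delta}{4}(R-S)$. Let $F$ be a finite dimensional representation of $\tG$ such that all the coordinates of its weights have absolute value at most $|\gamma| - 1$. Then $(\omega_{R, S} \otimes F)_{\g} = 0$.
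\end{lemme}

\begin{proof}
The hypothesis on $F$ is stable under duality and complex conjugation. So we may assume that $R > S$, hence $S < n$. We have to show that every $\g$-equivariant map $\omega_{R, S} \to F^{\vee}$ is zero.

Write $\g = \mathfrak{p}^{-} \oplus \mathfrak{k} \oplus \mathfrak{p}^{+}$. Let $\mathscr{H}^{+} \subseteq \omega_{R, 0}$ be the kernel of $\mathfrak{p}^{-}$, and let $\mathscr{H}^{-} \subseteq \omega_{0, S}$ be the kernel of $\mathfrak{p}^{+}$. These are the spaces of pluriharmonic polynomials. We recall the following facts from \cite{KV} and \cite[Chapter~3]{How2}.
\begin{enumerate}
\item $\omega_{R, 0} = \mathscr{U}(\mathfrak{p}^{+})\mathscr{H}^{+}$ and $\omega_{0, S} = \mathscr{U}(\mathfrak{p}^{-})\mathscr{H}^{-}$.
\item All the coordinates of the weights of $\omega_{R, 0}$ are at least $\frac{\delta}{4}R$.
\item Every $\tK$-type of $\mathscr{H}^{-}$ is the tensor product of the character with coordinates $-\frac{\delta}{4}S$ and a representation $\sigma^{\vee}$, where $\sigma$ is as follows.
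\begin{itemize}
\item If $\delta = 1$, it is a polynomial representation of $\U(n/2)$ whose Young diagram has at most $S$ boxes in its first two columns.
\item If $\delta = 2$, it is $\sigma_{1} \boxtimes \sigma_{2}^{\vee}$, where $\sigma_{1}$ and $\sigma_{2}$ are polynomial representations of $\U(p)$ and $\U(q)$ whose diagrams have at most $S$ rows in total.
\item If $\delta = 4$, it is a polynomial representation of $\U(n)$ whose diagram has at most $S$ rows.
\end{itemize}
\end{enumerate}

The space $\mathscr{H}^{+} \otimes \mathscr{H}^{-}$ generates $\omega_{R, S} = \omega_{R, 0} \otimes \omega_{0, S}$. Indeed, $\mathfrak{p}^{-}$ kills $\mathscr{H}^{+}$, so the submodule generated by this space contains $\mathscr{H}^{+} \otimes \omega_{0, S}$. If it contains $u \otimes \omega_{0, S}$, then for $X \in \mathfrak{p}^{+}$ it also contains the vectors $Xu \otimes w = X(u \otimes w) - u \otimes Xw$. By (1), it is the whole module.

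A non-zero map $\omega_{R, S} \to F^{\vee}$ is therefore non-zero on $\tau^{+} \otimes \tau^{-}$ for some $\tK$-types $\tau^{\pm} \subseteq \mathscr{H}^{\pm}$. Then $\tau^{-}$ is a constituent of $(\tau^{+})^{\vee} \otimes F^{\vee}$. By (2), all the coordinates of its weights are at most
\begin{equation*}
-\tfrac{\delta}{4}R + \gamma - 1 = -\tfrac{\delta}{4}S - 1.
\end{equation*}
So all the coordinates of the weights of the corresponding $\sigma$ are at least $1$. For $\delta = 1$, its diagram has two columns of length $n/2$. For $\delta = 2$, its two diagrams have $p$ and $q$ rows. For $\delta = 4$, its diagram has $n$ rows. In each case (3) gives $S \geq n$, which is a contradiction.
\end{proof}

\end{document}
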